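\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Alg}{\mathbb A}
\newcommand{\hh}{\mathfrak h}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\hess}{Hess}

\begin{document}

\title{The classification of radial and harmonic cubic minimal cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Hsiang's problem of classifying radial eigencubics, or equivalently Euclidean radial Hsiang algebras. Apart from the cube of a linear form and the family attached to symmetric Clifford systems there are exactly thirteen, one in each of the dimensions $2$, $5$, $8$, $9$, $12$, $14$, $15$, $18$, $21$, $26$, $27$, $30$, $54$. We extend this to a complete list of the irreducible harmonic cubics with minimal zero set. We also show that the Euclidean quasicomposition algebras of Fox and Tkachev form exactly seven isotopy classes, of dimensions $1,2,3,4,6,7,8$.
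\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper determines the commutative nonassociative algebras that lie behind the known cubic minimal cones. The zero set of an irreducible cubic form $u$ on $\R^n$ is minimal at its regular points exactly when $u$ divides
\[
\mathscr M(u)=|Du|^2\Delta u-\tfrac12\ip{Du}{D|Du|^2}.
\]
In 1967 Hsiang \cite{Hs} asked for all cubic solutions of
\begin{equation}\label{radial}
\mathscr M(u)=\mathrm{const}\cdot|x|^2u .
\end{equation}
These are the \emph{radial eigencubics}, and their algebras are the \emph{radial Hsiang algebras}.

The existing structure theory is due mainly to Tkachev \cite{TkCl,TkClass}, \cite[Ch.~6]{NTV}, after earlier work of Peng and Xiao (see \cite[\S2]{FT}). Symmetric Clifford systems give infinitely many solutions. The other nondegenerate solutions are called exceptional. They have one of $24$ pairs of Peirce dimensions, listed in \cite[Table~1]{FT}, and live in dimensions at most $72$. Some of these pairs were excluded in an unpublished manuscript of Tkachev, as reported in \cite{FT}. Existence and uniqueness remained undecided for others, and the existence question is still recorded as open in \cite{TkCh}.

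Fox and Tkachev \cite{FT} approached the problem by tripling. They proved that the triple of a Euclidean metrized algebra with involution is a Hsiang algebra if and only if the algebra is quasicomposition. They deduced that a quasicomposition algebra has dimension at most $24$ and defect in $\{0,1,2,4,8\}$, and they left open whether dimensions such as $5$, $9$, $10$, $18$ occur. Outside the radial case, Cui \cite{Cui} constructed irreducible harmonic minimal cubics in dimensions $8$, $14$, $26$, and proved that nonradial harmonic examples exist in no other essential dimension.

The results proved here are the following.
\begin{itemize}
\item \textbf{Radial eigencubics} (Theorem~\ref{thm:radial}). Exactly $13$ of the $24$ pairs occur, each for exactly one cubic. The previously known examples are thus the only ones.
\item \textbf{Harmonic cubics} (Theorem~\ref{thm:harmonic}). An irreducible harmonic cubic with minimal zero set is, after removal of unused variables, either radial or one of three explicit cubics.
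\item \textbf{Quasicomposition algebras} (Theorem~\ref{thm:quasi}). Up to isotopy these are the four Hurwitz algebras, the two cross product algebras and the vector color algebra. The bound $24$ improves to the sharp bound $8$, and the defect is at most $2$.
\end{itemize}

The Peirce decomposition, its fusion rules, and the hidden Jordan algebra that separates Clifford type from exceptional eigencubics all come from \cite{TkClass,NTV}. We rederive them in the form needed. A classification of algebras with a missing Peirce eigenvalue is announced in \cite{FT2}, and it would overlap with the easy cases $n_1=0$ and $n_2=0$ below. The main new step concerns $n_1\ge2$. We show that a Jordan frame induces operators on the $(-1)$-Peirce space that satisfy quaternionic relations. These operators must vanish unless the hidden Jordan algebra consists of real matrices. For the second result, the three nonradial examples and the restriction on their dimensions belong to Cui. We give a short independent argument that identifies each such cubic up to congruence.

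Section~\ref{sec:cubics} lists the examples and states the first two theorems. Section~\ref{sec:peirce} translates the equation into operator identities. Sections~\ref{sec:polar} and~\ref{sec:exc} classify radial Hsiang algebras, Section~\ref{sec:nonradial} treats the nonradial harmonic case, and Section~\ref{sec:quasi} treats quasicomposition algebras.

\section{Hsiang eigencubics}\label{sec:cubics}

\subsection{Examples}
Two cubic forms are \emph{congruent} if they differ by an isometry and a nonzero constant factor. A cubic has \emph{Clifford type} if it is congruent to
\[
\ip{P(y)v}{v},\qquad (y,v)\in\R^{m_0}\oplus\R^{m_1},\quad m_0,m_1\geq1,
\]
where $P(y)$ is symmetric, trace-free and linear in $y$, and $P(y)^2=|y|^2$. These cubics are radial eigencubics \cite{TkCl}.

Write $\F_d=\R,\C,\mathbb H,\mathbb O$ for $d=1,2,4,8$. Let $H_r(\F_d)$ be the space of Hermitian $r\times r$ matrices, with $X\circ Y=\frac12(XY+YX)$ and $\ip XY=\tr(X\circ Y)$. Let $H_r^0(\F_d)$ be its trace-free part and $X_0$ the projection of $X$ to that part. For $d=0$ we mean real diagonal matrices. The last column of Table~\ref{tab} is explained in Section~\ref{sec:peirce}.

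\begin{table}[ht]
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|c|c|c|c|c}
type & space & cubic & $d$ & $n$ & $(n_1,n_2)$\\\hline
I & $H_3^0(\F_d)$ & $\tr X^3$ & $0,1,2,4,8$ & $2,5,8,14,26$ & $(d+1,0)$\\
II & $H_4^0(\F_d)$ & $\tr X^3$ & $1,2,4$ & $9,15,27$ & $(0,3d+2)$\\
III & $H_3(\F_d)\otimes\C$ & $\re\det Z$ & $1,2,4,8$ & $12,18,30,54$ & $(1,3d+2)$\\
IV & $(\im\mathbb O)^3$ & $\ip{x_1\times x_2}{x_3}$ & $1$ & $21$ & $(4,5)$
\end{tabular}
\medskip
\caption{The exceptional radial eigencubics.}\label{tab}
\end{table}

The next statement is known \cite[Ch.~6]{NTV}. We recall the reasons.

\begin{proposition}\label{prop:examples}
The cubics in Table~\ref{tab} are radial eigencubics, and none has Clifford type.
\end{proposition}

\begin{proof}
In each case the isometries preserving $u$ act irreducibly. Hence $\Delta u=0$, and $|\hess u|^2$ is a multiple of $|x|^2$. Type I consists of Cartan's cubics, and type IV is the triple of a cross product algebra \cite[Theorem~6.3]{FT}. For type II, Newton's identities show that $\hess u(Du,Du)$ is a multiple of
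$\tr X^5-\frac12|X|^2\tr X^3=\frac13|X|^2\tr X^3$.
For type III one has $Du=\overline{Z^\#}$, where $Z^\#$ is the adjoint. The identity $Z^{\#\#}=(\det Z)Z$ gives $\hess u(Du,Du)=2|Z|^2u$.

For a Clifford type cubic, $|\hess u|^2$ is a multiple of $m_1|y|^2+2m_0|v|^2$. This is proportional to the metric only if $m_1=2m_0$, and then $n\in\{3,6,12,24\}$ by the Hurwitz--Radon theorem. For $n=12$ such a cubic has a $4$-dimensional linear space of critical points. The critical points of $\re\det$ on complex symmetric $3\times3$ matrices are the matrices of rank at most one, and a linear space of these has real dimension at most $2$.
\end{proof}

\subsection{The classification}

\begin{theorem}\label{thm:radial}
A nonzero cubic solution of \eqref{radial} is congruent to $x_1^3$, or has Clifford type, or is congruent to exactly one of the thirteen cubics in Table~\ref{tab}.
\end{theorem}

\begin{theorem}\label{thm:harmonic}
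Let $u$ be an irreducible harmonic cubic form with minimal zero set, and discard the directions on which $u$ does not depend. Then $u$ has Clifford type, or is congruent to a cubic of Table~\ref{tab} with $n\ge5$, or is congruent to
\begin{equation}\label{nonrad}
2\tr X^3+\xi^*X\xi,\qquad (X,\xi)\in H_3^0(\F_d)\oplus\F_d^3,\quad d\in\{1,2,4\}.
\end{equation}
Conversely, the cubics \eqref{nonrad} are irreducible, harmonic and nonradial, and their zero sets are minimal.
\end{theorem}

The proofs rely on the following published results.
\begin{itemize}
\item[(F1)] A nonzero cubic solution of \eqref{radial} is harmonic or congruent to $x_1^3$ \cite{TkClass}, \cite[\S6.6]{NTV}.
\item[(F2)] A cubic form $f$ with $|Df|^2=9|x|^4$ is, up to an isometry, either $x_1^3-3x_1(x_2^2+\dots+x_n^2)$ with $n\ge1$, or $\sqrt6\tr X^3$ on $H_3^0(\F_d)$ with $d\in\{1,2,4,8\}$ \cite{TkEik}.
\item[(F3)] Let $d\in\{1,2,4,8\}$. Every element of $H_3(\F_d)$ is diagonalized by an automorphism. If a nonzero Euclidean space $M$ carries a unital Jordan representation of $H_3(\F_d)$ by symmetric operators, then $d\le4$ and $M$ is an orthogonal sum of copies of $\F_d^3$ \cite{FK,Ja}.
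\end{itemize}

\section{Metrized algebras and the Peirce decomposition}\label{sec:peirce}

\subsection{Expansion at an idempotent}
A cubic form $u$ on a Euclidean space $\Alg$ determines a commutative product for which $\ip{xy}{z}$ is totally symmetric and $u(x)=\ip{x}{x^2}$. Put $L(x)y=xy$ and $x^3=xx^2$. Then $Du=3x^2$ and $\hess u=6L(x)$. So $u$ is harmonic if and only if $\tr L(x)=0$ for all $x$, and in this case $\Alg$ is called \emph{exact}. A harmonic $u$ divides $\mathscr M(u)$ if and only if
\begin{equation}\label{H}
\ip{x^2}{x^3}=Q(x)\,u(x)
\end{equation}
for a quadratic form $Q$. We also write $Q$ for the associated symmetric operator.

Scale $u\ne0$ so that its maximum on the unit sphere is $1$. Every maximum point $c$ is then an idempotent with $|c|=1$. For any such unit idempotent let $\Lambda$ be the restriction of $L(c)$ to $c^\perp$, and let $\Alg_c(\lambda)$ be the eigenspaces of $\Lambda$. For $y,y'\in c^\perp$ put $q(y)=\ip{\Lambda y}{y}$, and let $y\cdot y'$ be the projection of $yy'$ to $c^\perp$. Finally put
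\[
F(\lambda_1,\lambda_2,\lambda_3)=4\sum_{i\le j}\lambda_i\lambda_j+2\sum_i\lambda_i-3 .
\]
Exactness is not assumed in the rest of this section.

\begin{lemma}\label{lem:expand}
Suppose that \eqref{H} holds and that $c$ is a unit idempotent.
\begin{enumerate}
\item[(i)] $Qc=c$, and $Q=4\Lambda^3+4\Lambda^2-\Lambda$ on $c^\perp$.
\item[(ii)] If $y_i\in\Alg_c(\lambda_i)$ and $\ip{y_1y_2}{y_3}\ne0$, then $F(\lambda_1,\lambda_2,\lambda_3)=0$.
\item[(iii)] For all $y\in c^\perp$,
\begin{equation}\label{E}
\ip{y\cdot y}{\Lambda(y\cdot y)+4\,y\cdot\Lambda y}=q(y)\bigl(3Q(y)-q(y)-4|\Lambda y|^2\bigr).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For $x=tc+y$ we have $u(x)=t^3+3tq+u(y)$ and $x^2=(t^2+q)c+2t\Lambda y+y\cdot y$. Up to terms free of $t$, the left side $\ip{x}{x^2x^2}$ of \eqref{H} equals
\begin{multline*}
t^5+t^3\ip{(4\Lambda^3+4\Lambda^2+2\Lambda)y}{y}
+t^2\bigl(\ip{(4\Lambda^2+2\Lambda)y}{y\cdot y}+4\ip{y}{\Lambda y\cdot\Lambda y}\bigr)\\
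+t\bigl(q^2+4q|\Lambda y|^2+\ip{y\cdot y}{\Lambda(y\cdot y)+4\,y\cdot\Lambda y}\bigr).
\end{multline*}
Comparing the coefficients of $t^5,t^4,t^3$ gives (i). The coefficient of $t^2$ must equal $u(y)$, and polarizing this identity gives (ii). The coefficient of $t$ gives (iii).
\end{proof}

\subsection{The radial identities}
Suppose that $Q$ is a multiple of $|x|^2$. By Lemma~\ref{lem:expand}(i), $Q(x)=|x|^2$ and $(\Lambda+1)(4\Lambda^2-1)=0$. Therefore
\[
\Alg=\R c\oplus A\oplus B\oplus C,\qquad A=\Alg_c(-1),\quad B=\Alg_c(-\tfrac12),\quad C=\Alg_c(\tfrac12).
\]
The \emph{Peirce dimensions} are $n_1=\dim A$ and $n_2=\dim B$. Among these three eigenvalues, the zeros of $F$ are, up to order,
\begin{equation}\label{triples}
(-1,-\tfrac12,\tfrac12),\quad(-1,\tfrac12,\tfrac12),\quad(-\tfrac12,-\tfrac12,-\tfrac12),\quad(-\tfrac12,\tfrac12,\tfrac12).
\end{equation}
For $a\in A$, $b\in B$, $z\in C$ the product therefore has the form
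\begin{align*}
a^2&=-|a|^2c, & b^2&=-\tfrac12|b|^2c+b*b, & z^2&=\tfrac12|z|^2c+p(z)+r(z),\\
ab&=\tfrac12E_ab=\tfrac12S_ba, & az&=\tfrac12E_a^tz+P_az, & bz&=\tfrac12S_b^tz+R_bz .
\end{align*}
Here $*$ is a commutative product on $B$. The linear maps $E_a\colon B\to C$ and $S_b\colon A\to C$ are two notations for one bilinear map. The operators $P_a,R_b$ on $C$ are symmetric. The vectors $p(z)\in A$ and $r(z)\in B$ are given by $\ip{p(z)}a=\ip{P_az}z$ and $\ip{r(z)}b=\ip{R_bz}z$. Thus $*$, $S$, $P$, $R$ determine the algebra.

\begin{lemma}\label{lem:ident}
The following identities hold:
\begin{align}
|b*b|^2&=\tfrac12|b|^4, & |p(z)|^2+\tfrac32|r(z)|^2&=\tfrac34|z|^4,\label{i1}\\
S_b^tS_b&=|b|^2, & E_a^tE_a&=|a|^2,\label{i2}\\
P_aE_a&=0, & P_a^2&=\tfrac34(|a|^2-E_aE_a^t),\label{i3}\\
R_bS_b&=-S_{b*b}, & 2R_b^2&=R_{b*b}+S_bS_b^t+\tfrac12|b|^2,\label{i4}\\
R_{b*b}S_b&=-\tfrac12|b|^2S_b, & E_a^tR_bE_ab'&=-|a|^2\,b*b'.\label{i5}
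\end{align}
\end{lemma}

\begin{proof}
Take $y=a+b+z$ in \eqref{E}. The components of $y\cdot y$ in $A$, $B$, $C$ are
\[
p+S_b^tz,\qquad b*b+r+E_a^tz,\qquad E_ab+2P_az+2R_bz .
\]
Those of $\Lambda(y\cdot y)+4\,y\cdot\Lambda y$ are
\[
p-S_b^tz,\qquad -\tfrac52b*b+\tfrac32r-\tfrac32E_a^tz,\qquad -\tfrac52E_ab-P_az+R_bz .
\]
The right side of \eqref{E} is $(-|a|^2-\frac12|b|^2+\frac12|z|^2)(\frac52|b|^2+\frac32|z|^2)$. Now separate the terms by their degrees in $a,b,z$. The types $b^4$ and $z^4$ give \eqref{i1}, and $a^2b^2$ gives \eqref{i2}. The types $a^2bz$ and $a^2z^2$ give \eqref{i3}, and $ab^2z$ and $b^2z^2$ give \eqref{i4}.

Differentiating \eqref{i1} gives $b*(b*b)=\frac12|b|^2b$. Polarizing the first identity of \eqref{i4} then gives
$R_bS_{b*b}+R_{b*b}S_b=-|b|^2S_b$.
Multiplying the second identity of \eqref{i4} by $S_b$ on the right gives
$-2R_bS_{b*b}=R_{b*b}S_b+\frac32|b|^2S_b$.
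Together these prove the first identity of \eqref{i5}.

The trilinear form $\ip{R_bE_ab'}{E_ab''}+|a|^2\ip{b*b'}{b''}$ is symmetric in $b',b''$. By \eqref{i4} and \eqref{i2} it is skew in $b,b'$. Hence it vanishes.
\end{proof}

Let $e\in B$ be a unit vector with $e*e=e/\sqrt2$, and put $U_e=\sqrt2R_e$. By \eqref{i4},
\begin{equation}\label{U}
U_e=-1\ \text{ on }S_eA,\qquad (U_e-1)(U_e+\tfrac12)=0\ \text{ on }C\ominus S_eA,
\end{equation}
where $\ominus$ denotes the orthogonal complement.

\begin{lemma}\label{lem:eik}
If $B=0$, then $|x^2|^2=|x|^4$ on $\Alg$.
\end{lemma}

\begin{proof}
For $x=tc+a+z$ we have
$x^2=(t^2-|a|^2+\frac12|z|^2)c+(p(z)-2ta)+(tz+2P_az)$.
Take the squared norm and use $|p(z)|^2=\frac34|z|^4$ and $P_a^2=\frac34|a|^2$. The terms in $\ip{P_az}z$ cancel, and the rest is $(t^2+|a|^2+|z|^2)^2$.
\end{proof}

\section{Polar algebras}\label{sec:polar}

In this section and the next, $\Alg$ is exact and satisfies \eqref{H} with $Q(x)=|x|^2$. The equations $\tr L(c)=0$ and $\tr L(b)=0$ read
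\begin{equation}\label{dimC}
\dim C=2n_1+n_2-2,\qquad \tr R_b=-\tr(b'\mapsto b*b').
\end{equation}
If $B\neq0$, then by \eqref{i1} the cubic $\sqrt2\ip b{b*b}$ is one of those in (F2). The first alternative in (F2) leads to the algebras of Clifford type cubics, called \emph{polar} algebras.

\begin{proposition}\label{prop:polar}
Suppose that some unit vector $e\in B$ satisfies $e*e=e/\sqrt2$ and $e*b=-b/\sqrt2$ for all $b\in B\ominus\R e$. Then $u$ has Clifford type.
\end{proposition}

\begin{proof}
By \eqref{dimC}, $\tr U_e=n_2-2$. So by \eqref{U} the trace of $U_e$ on $C\ominus S_eA$ is $n_1+n_2-2$, which is the dimension of this space. Hence $U_e=1$ there.

Put $w=(c+\sqrt2e)/\sqrt3$, so that $|w|=1$ and $w^2=0$. The operator $\sqrt3L(w)$ has eigenvalues $0,\frac32$ on the span of $c$ and $e$. It equals $-\frac32$ on $B\ominus\R e$ and $\frac32$ on $C\ominus S_eA$. On the span of $a$ and $S_ea$ its matrix is
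\[
\begin{pmatrix}-1&1/\sqrt2\\1/\sqrt2&-1/2\end{pmatrix}.
\]
Thus $V_0=\ker L(w)$ is spanned by $w$ and the vectors $a+\sqrt2E_ae$, $a\in A$.

Let $|a|=1$. Then $a(E_ae)=\frac12e$. Polarizing $P_aE_a=0$ gives
$\ip{P_{a'}E_ae}{E_ae}=-\ip{E_{a'}e}{P_aE_ae}=0$,
so $p(E_ae)=0$. By \eqref{i5}, $r(E_ae)=-e/\sqrt2$. Therefore
\[
(a+\sqrt2E_ae)^2=-c+\sqrt2e+(c-\sqrt2e)=0 ,
\]
and it follows that $V_0V_0=0$.

Let $y\in V_0$ be a unit vector and write $L=L(y)$. Substitute $x=ty+v$ with $v\perp y$ in \eqref{H}. The coefficients of $t^3$ and $t^2$ give
\[
4L^3=3L,\qquad 4\ip{L^2v}{v^2}+4\ip{v}{(Lv)^2}=u(v).
\]
By the first identity the rank of $L(y)$ is $\frac43\tr L(y)^2$. It is therefore constant on the unit sphere of $V_0$, which is connected or equals $\{\pm w\}$. Hence $\ker L(y)=V_0$ and $L(y)^2=\frac34$ on $V_1=V_0^\perp$.

Polarize the second identity on three eigenvectors with eigenvalues $\pm\sqrt3/2$. Its left side becomes $6$ or $2$ times its right side, so $u=0$ on $V_1$. Thus $u(y+v)=3\ip{L(y)v}{v}$ on $V_0\oplus V_1$, and this has Clifford type.
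\end{proof}

\section{Exceptional Hsiang algebras}\label{sec:exc}

It remains to consider the case
\[
B=H_3^0(\F_d),\qquad b*b'=\sqrt3\,(b\circ b')_0,\qquad d\in\{1,2,4,8\}.
\]
Here $n_2=3d+2$, $\dim C=2n_1+3d$ and $\tr R_b=0$.

\subsection{The cases $n_1=0$ and $n_1=1$}

\begin{proposition}\label{prop:small}
If $n_1\le1$, then $\Alg$ is determined up to isometric isomorphism by $n_1$ and $d$. If $n_1=0$, then $d\le4$.
\end{proposition}

\begin{proof}
Let $n_1=0$. Then \eqref{i4} says that $t1+b\mapsto t+\frac2{\sqrt3}R_b$ is a unital Jordan representation of $H_3(\F_d)$ on $C$. Since $\dim C=3d$, (F3) gives $d\le4$ and $C=\F_d^3$.

Let $n_1=1$, and let $a\in A$ be a unit vector. Since $\dim C=\dim B$, the map $E_a$ is an isometry onto $C$. Then $P_a=0$ by \eqref{i3}, and $R$ is determined by \eqref{i5}.
\end{proof}

\subsection{The operators attached to a frame}
By \eqref{i2} we can write
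\[
S_b^tS_{b'}=\ip b{b'}+\omega(b,b'),
\]
where $\omega(b,b')$ is a skew operator on $A$ and $\omega$ is alternating in $b,b'$. The operator $S_b^tS_{b*b}=-S_b^tR_bS_b$ is symmetric. Hence $\omega(b,b*b)=0$, and by polarization
\begin{equation}\label{cyc}
\omega(b,b'*b'')+\omega(b',b''*b)+\omega(b'',b*b')=0 .
\end{equation}

Let $\hh\subset B$ be the plane of diagonal matrices. Put
\[
e_1=\diag(2,-1,-1)/\sqrt6,\qquad \alpha_1=\diag(0,1,-1)/\sqrt2 .
\]
For $x\in\F_d$ let $b_1(x)$ have the entry $x/\sqrt2$ in position $(2,3)$, its conjugate in position $(3,2)$, and zeros elsewhere. Define $e_k,\alpha_k,b_k(x)$ for $k=2,3$ by permuting indices cyclically. Each pair $e_k,\alpha_k$ is an orthonormal basis of $\hh$. Moreover $\sum e_k=\sum\alpha_k=0$, and $\ip{\alpha_j}{\alpha_k}=-\frac12$ for $j\ne k$. With $\kappa=\sqrt6/4$, matrix multiplication gives
\begin{gather}
e_k*e_k=e_k/\sqrt2,\qquad \alpha_k*\alpha_k=b_k(x)*b_k(x)=-e_k/\sqrt2\quad(|x|=1),\label{m1}\\
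\alpha_3*b_1(x)=-\kappa b_1(x),\quad \alpha_3*b_2(y)=\kappa b_2(y),\quad b_1(x)*b_2(y)=\kappa b_3(\overline{xy}).\label{m2}
\end{gather}
By \eqref{m1}, $\omega(e_k,\alpha_k)=0$ and $\omega(e_k,b_k(x))=0$. In particular $a\otimes h\mapsto S_ha$ embeds $A\otimes\hh$ isometrically in $C$. Let $W$ be the image, and put $Z=C\ominus W$, so that $\dim Z=3d$. Define skew operators on $A$ by
\[
J_k(x)=\omega(\alpha_k,b_k(x)).
\]

\begin{lemma}\label{lem:frame}
The operator $U_{e_k}$ preserves $W$. It equals $-1$ on $S_{e_k}A$ and $1$ on $S_{\alpha_k}A=W\ominus S_{e_k}A$. There are an orthogonal splitting $Z=Z_1\oplus Z_2\oplus Z_3$ with $\dim Z_k=d$, and linear maps $T_k(x)\colon A\to Z_k$, such that
\begin{equation}\label{Sb}
S_{b_k(x)}=S_{\alpha_k}J_k(x)+T_k(x).
\end{equation}
For every cyclic permutation $(i,j,k)$ of $(1,2,3)$ and all $x,y\in\F_d$,
\begin{equation}\label{JJ}
J_i(x)J_j(y)=-J_j(y)J_i(x)=-J_k(\overline{xy}).
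\end{equation}
\end{lemma}

\begin{proof}
By \eqref{i5} and \eqref{m1}, $U_{e_k}S_b=S_b$ for $b=\alpha_k$ and for $b=b_k(x)$. Together with \eqref{U} this proves the first assertion.

It follows that $U_{e_k}$ preserves $Z$ and has trace zero there. By \eqref{U}, the operator $\frac13(1+2U_{e_k})|_Z$ is an orthogonal projection, and its trace is $d$. These three projections sum to the identity, so their images $Z_k$ are mutually orthogonal. The $1$-eigenspace of $U_{e_k}$ is $S_{\alpha_k}A\oplus Z_k$. It contains the image of $S_{b_k(x)}$, and this proves \eqref{Sb}.

Since $Z_1\perp Z_2$, formula \eqref{Sb} gives
\[
\omega(b_1(x),b_2(y))=\ip{\alpha_1}{\alpha_2}J_1(x)^tJ_2(y)=\tfrac12J_1(x)J_2(y).
\]
Apply \eqref{cyc} to $\alpha_3,b_1(x),b_2(y)$ and use \eqref{m2}. The result is
$J_3(\overline{xy})+2\omega(b_1(x),b_2(y))=0$.
Thus $J_1(x)J_2(y)=-J_3(\overline{xy})$. This operator is skew, so its two factors anticommute. The other cases follow by cyclic symmetry.
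\end{proof}

Write $I_k=J_k(1)$. These operators anticommute, and $I_iI_j=-I_k$ for cyclic $(i,j,k)$.

\begin{proposition}\label{prop:dbig}
If $d\ge2$, then $n_1\le1$.
\end{proposition}

\begin{proof}
Choose $\iota\in\F_d$ with $\iota^2=-1$, and put $J=J_1(\iota)$. By \eqref{JJ}, $J$ anticommutes with $I_2$ and $I_3$. So it commutes with $I_1=-I_2I_3$. Also by \eqref{JJ}, $JI_2=I_1J_2(\iota)$ and $JJ_2(\iota)=I_3$. Therefore
\[
J^2I_2=JI_1J_2(\iota)=I_1JJ_2(\iota)=I_1I_3=I_2 .
\]
Since $J$ is skew, $J^2$ is negative semidefinite, and so $I_2=0$. Then \eqref{JJ} shows that all $J_k(x)$ vanish. This means that $\omega(\hh,B)=0$.

The same argument applies to the image of $\hh$ under any automorphism of $H_3(\F_d)$. By (F3) these images cover $B$, so $\omega=0$. Thus $A\otimes B$ embeds isometrically in $C$, and $n_1n_2\le 2n_1+n_2-2$. Equivalently $(n_1-1)(n_2-2)\le0$, and $n_2>2$.
\end{proof}

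\subsection{The case $d=1$}

\begin{proposition}\label{prop:done}
If $d=1$ and $n_1\ge2$, then $n_1=4$, and $\Alg$ is unique up to isometric isomorphism.
\end{proposition}

\begin{proof}
Write $b_k=b_k(1)$ and $T_k=T_k(1)$. Let $AB\subset C$ be the span of all $S_ba$.

\emph{Step 1: a quaternionic structure.} The relations among the $I_k$ imply $I_1^2=I_2^2=I_3^2$ and $I_1^3=-I_1$. Hence $A=A'\oplus A_0$, where $A_0$ is the common kernel of the $I_k$, and $I_k^2=-1$ on $A'$. In particular $\dim A'=4m$ for some $m$.

By \eqref{Sb} and \eqref{i2}, $|T_ka|^2=|a|^2-|I_ka|^2$. So $T_k$ vanishes on $A'$ and embeds $A_0$ in the line $Z_k$. Thus $\dim A_0\le1$ and $m\ge1$. Moreover $AB=W$ if $A_0=0$, and $AB=C$ otherwise. Let $W'\subset W$ be the image of $A'\otimes\hh$. It has dimension $8m$ and contains $S_bA'$ for all $b\in B$, because $S_{b_k}=S_{\alpha_k}I_k$ on $A'$.

\emph{Step 2: $P_aW'\perp AB$ for all $a\in A'$.} For $z\in C$ and $b\in B$ define an operator $\Psi_z(b)$ on $A'$ by
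\[
\ip{\Psi_z(b)a'}{a}=\ip{P_aS_ba'}{z}.
\]
It is skew, because $P_aS_ba=0$ by \eqref{i3}. Since $\Psi_z(b_k)=\Psi_z(\alpha_k)I_k$ is also skew,
\begin{equation}\label{anti}
\Psi_z(\alpha_k)\ \text{ anticommutes with }I_k .
\end{equation}
By \eqref{i3} and the symmetry of $P_a$, the form
\[
\phi_{b,b'}(a,a',a'')=\ip{P_aS_ba'}{S_{b'}a''}
\]
is alternating in $a,a',a''\in A$. It is unchanged when $(b,a')$ and $(b',a'')$ are exchanged, so it is also alternating in $b,b'$. Hence
$\phi_{\alpha_1,\alpha_2}=\phi_{\alpha_2,\alpha_3}=\phi_{\alpha_3,\alpha_1}$.
For fixed $a''\in A$ this common form defines an operator on $A'$, which by \eqref{anti} anticommutes with all three $I_k$. Since $I_3=-I_1I_2$, the operator is zero. This proves $P_aW'\perp W$ for $a\in A'$.

Now let $a,a'\in A'$, $a''\in A$, $h\in\hh$ and $b'\in B$. Then
$\phi_{h,b'}(a,a',a'')=-\ip{P_aS_{b'}a'}{S_ha''}=0$,
because $S_{b'}a'\in W'$. This completes Step 2.

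\emph{Step 3: $n_1=4$.} Let $a\in A'$ be a unit vector. By \eqref{i3} the kernel of $P_a$ is $E_aB$, a $5$-dimensional subspace of $W'$. So Step 2 gives
\[
8m-5\le\dim(C\ominus AB).
\]
The right side is $3$ if $A_0=0$, and $0$ otherwise. Hence $A_0=0$ and $m=1$. Moreover $AB=W=W'$, and $P_aW=Z$ for every $a\ne0$.

\emph{Step 4: uniqueness.} The space $A\cong\R^4$ with the operators $I_k$ is unique up to isometry. We identify $W$ with $A\otimes\hh$, and then \eqref{Sb} determines $S$.

Let $e$ be the image of $e_1$ under an automorphism of $H_3(\R)$. Steps 1--3 apply to the corresponding image of $\hh$, and give the same space $W=AB$. By Lemma~\ref{lem:frame}, $U_e$ is $-1$ on $S_eA$ and $1$ on $W\ominus S_eA$. These vectors $e$ span $B$. So every $R_b$ preserves $W$ and $Z$, and $R_b|_W$ is determined.

A skew operator on $\R^4$ that anticommutes with $I_k$ is a combination of the other two $I_j$. By \eqref{anti}, $\Psi_z(h)$ is thus a combination of $I_1,I_2,I_3$ for $h\in\hh$, and the coefficient of $I_k$ vanishes at $h=\alpha_k$. So there are $\zeta_1,\zeta_2,\zeta_3\in Z$ with
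\[
P_aS_ha'=\sum_k\ip h{e_k}\ip{I_ka'}{a}\,\zeta_k\qquad(h\in\hh,\ a,a'\in A).
\]
Fix a unit vector $a$. The vectors $S_{e_k}I_ka$ are orthonormal and orthogonal to $E_aB$, and $P_a$ maps them to $-\zeta_k$. By \eqref{i3}, $\ip{\zeta_j}{\zeta_k}=\frac34\delta_{jk}$. So $P|_W$ is determined up to an isometry of $Z$. Also $P_aZ=P_a^2W\subset W$, so $P$ is determined on all of $C$.

It remains to determine $R_b|_Z$. Let $z_\pm\in C$ satisfy $P_az_\pm=\pm\frac{\sqrt3}2z_\pm$. Then $E_a^tz_\pm=0$. The vectors $c_\pm=-\frac12c\mp\frac{\sqrt3}2a$ are unit idempotents, and $c_\pm z_\pm=-z_\pm$. The multiplication table at $c_\pm$ gives $z_\pm^2=-|z_\pm|^2c_\pm$, so $\ip{R_bz_\pm}{z_\pm}=0$. Every $w\in W\ominus E_aB$ has the form $z_++z_-$, and therefore
\[
\ip{R_bP_aw}{P_aw}=-\tfrac34\ip{R_bw}{w}.
\]
Since $P_aw$ ranges over $Z$, this determines $R_b|_Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:radial}]
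By (F1) we may assume that $u$ is harmonic. Suppose that it does not have Clifford type. If $B=0$, then $u$ has type I by Lemma~\ref{lem:eik} and (F2), since the first cubic in (F2) is harmonic only for $n=2$.

If $B\ne0$, then (F2) and Proposition~\ref{prop:polar} give $B=H_3^0(\F_d)$. By Propositions~\ref{prop:small}, \ref{prop:dbig} and~\ref{prop:done}, either $n_1=0$ and $d\le4$, or $n_1=1$, or $(n_1,d)=(4,1)$. In each case $\Alg$ is determined by $(n_1,d)$. The resulting dimensions $n=3(n_1+2d+1)$ are $9,15,27$; $12,18,30,54$; and $21$.

So there is at most one such cubic in each dimension listed in Table~\ref{tab}, and none in any other dimension. Proposition~\ref{prop:examples} supplies one in each listed dimension.
\end{proof}

\section{Nonradial harmonic eigencubics}\label{sec:nonradial}

Now let $u$ be harmonic and satisfy \eqref{H} with an arbitrary $Q$. Let $c$ be a maximum point of $u$ on the unit sphere, with $u(c)=1$.

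\subsection{The Peirce spectrum}

\begin{lemma}\label{lem:spectrum}
The eigenvalues of $\Lambda$ lie in $\{-1,-\frac12,-\frac16,0,\frac13,\frac12\}$.
\end{lemma}

\begin{proof}
Let $y\in\Alg_c(\lambda)$ be a unit vector. The average of $u$ over the two points $c\cos\vartheta\pm y\sin\vartheta$ is $\cos^3\vartheta+3\lambda\cos\vartheta\sin^2\vartheta$, and it is at most $1$. Taking $\vartheta\to0$ and $\vartheta=2\pi/3$ gives $-1\le\lambda\le\frac12$. With $z=y\cdot y$, identity \eqref{E} becomes
\begin{equation}\label{Ey}
\ip{z}{(\Lambda+4\lambda)z}=4\lambda^2(3\lambda-1)(\lambda+1).
\end{equation}

Assume that $\lambda\notin\{-1,-\frac12,0,\frac13,\frac12\}$. Then $z\ne0$. By Lemma~\ref{lem:expand}(ii), the polynomial
\[
\varphi(\mu)=F(\lambda,\lambda,\mu)=4\mu^2+(8\lambda+2)\mu+12\lambda^2+4\lambda-3
\]
has a root $\mu\in[-1,\frac12]$. Its other root $\mu'=-2\lambda-\frac12-\mu$ lies outside this interval. Indeed, otherwise we would have
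\[
\varphi(-1)=(6\lambda+1)(2\lambda-1)\ge0,\qquad \varphi(\tfrac12)=12\lambda^2+8\lambda-1\ge0 .
\]
These inequalities force $\lambda<-\frac34$, and then $\mu+\mu'>1$, which is impossible.

So $z\in\Alg_c(\mu)$, and by \eqref{Ey} the number $k=|z|^2>0$ is the same for all unit $y\in\Alg_c(\lambda)$. Note that $F(\lambda,\lambda,\lambda)=3(2\lambda+1)(4\lambda-1)$. If $\lambda=\frac14$, then $\mu=\frac14$ and \eqref{Ey} gives $k<0$. Hence $\frac14$ is not an eigenvalue, $\mu\ne\lambda$, and $u(y)=\ip yz=0$.

The roots of $F(\lambda,\mu,\cdot)$ are $\lambda$ and $\mu'$, so $y\cdot z\in\Alg_c(\lambda)$. Differentiating $|y\cdot y|^2=k|y|^4$ within $\Alg_c(\lambda)$ gives $y\cdot z=ky$. Thus $y^3=(\lambda^2+k)y$. The gradient of \eqref{H} is
\[
4xx^3+x^2x^2=3Q(x)x^2+2u(x)Qx .
\]
At $x=y$ it shows that $y^2y^2=\gamma y^2$ for some $\gamma\in\R$. Since $y^2=\lambda c+z$, this means
\[
z\cdot z=(\gamma-2\lambda\mu)z,\qquad \lambda^2+\mu k=\gamma\lambda .
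\]
If $z\cdot z\ne0$, then $F(\mu,\mu,\mu)=0$, so $\mu=-\frac12$. But $\varphi(-\frac12)=12\lambda^2-3\neq0$. Hence $z\cdot z=0$, and $\mu k=\lambda^2(2\mu-1)$. Applying \eqref{Ey} to $z/|z|$ gives $\mu\in\{-1,0,\frac13\}$. Only $\mu=-1$ is compatible with $k>0$ and $\lambda\ne0$. Then $\varphi(-1)=0$, so $\lambda=-\frac16$.
\end{proof}

With $j_i=6\lambda_i$, the equation $F=0$ reads
\[
j_1^2+j_2^2+j_3^2+(j_1+j_2+j_3+3)^2=63 .
\]
The representations of $63$ as a sum of four squares are $49+9+4+1$, $36+25+1+1$, $36+9+9+9$ and $25+25+9+4$. So for the eigenvalues in Lemma~\ref{lem:spectrum}, the zeros of $F$ are the triples \eqref{triples} and
\begin{equation}\label{triples2}
(\tfrac12,\tfrac13,-\tfrac16),\qquad(-1,-\tfrac16,-\tfrac16).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:harmonic}}
No triple in \eqref{triples} or \eqref{triples2} contains $0$. So $u$ does not depend on the directions in $\Alg_c(0)$, and we discard them. Then $\Alg=V\oplus M$, where
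\[
V=\R c\oplus A\oplus B\oplus C,\qquad M=M_+\oplus M_-,\qquad M_+=\Alg_c(\tfrac13),\quad M_-=\Alg_c(-\tfrac16),
\]
and $A,B,C$ are defined as before. By Lemma~\ref{lem:expand}(i), $Q=1$ on $V$ and $Q=\frac7{27}$ on $M$. The lists of triples show that $VV\subset V$, $VM\subset M$, $MM\subset V$ and $BM=0$. If $M=0$, then Theorem~\ref{thm:radial} applies. Assume that $M\ne0$.

For $v\in V$ put $\rho(v)=L(v)|_M$, and substitute $x=v+m$ in \eqref{H}. The part of degree $0$ in $m$ says that $V$ satisfies \eqref{H} with $Q(v)=|v|^2$. So Lemmas~\ref{lem:ident} and~\ref{lem:eik} apply to $V$. The parts of degree $2$ and $4$ in $m$ are
\begin{gather}
4\rho(v)^3+2\rho(v)\rho(v^2)+2\rho(v^2)\rho(v)+2\rho(v^3)=3|v|^2\rho(v)+\tfrac7{27}u(v),\label{deg2}\\
4\ip{\rho(v)m}{\rho(m^2)m}+\ip{v}{m^2m^2}=\tfrac79|m|^2\ip v{m^2}.\label{deg4}
\end{gather}
For $b\in B$ we have $b^3\in-\frac12u(b)c+B$. So \eqref{deg2} gives $u(b)\bigl(\rho(c)+\frac7{27}\bigr)=0$, and hence $u=0$ on $B$. By \eqref{i1}, $B=0$. By Lemma~\ref{lem:eik}, $u|_V$ is one of the cubics in (F2).

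Every nonzero idempotent of $V$ now has unit length, so it is a maximum point of $u$ and can serve as $c$. The spaces $V$ and $M$ do not change, since they are eigenspaces of $Q$.

\emph{Case 1: $u|_V$ is the first cubic in \textup{(F2)}.} Choose $c$ so that $u(tc+a)=t^3-3t|a|^2$ on $V$. Then $C=0$. Take $y=m_++m_-$ with $m_\pm\in M_\pm$ in \eqref{E}. By \eqref{triples2} the left side does not depend on $m_+$. The right side is $\frac56|m_-|^2(\frac13|m_+|^2-\frac16|m_-|^2)$. So $M_+=0$ or $M_-=0$.

If $M_-=0$, then $u=t(t^2-3|a|^2+|m_+|^2)$ is reducible. Suppose that $M_+=0$. By \eqref{Ey} and \eqref{triples2}, $m_-\cdot m_-$ is a nonzero element of $A$ whenever $m_-\ne0$. Thus $A\neq0$, and $\tr L(c)=1-\dim A-\frac16\dim M_-<0$. Both possibilities contradict the hypotheses.

\emph{Case 2: $V=H_3^0(\F_d)$ with $u(X)=\sqrt6\tr X^3$.} At each nonzero idempotent $v$ of $V$, the eigenvalues of $\rho(v)$ lie in $\{\frac13,-\frac16\}$. So these idempotents satisfy
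\[
6\rho(v)^2=\rho(v^2)+\tfrac13|v|^2 .
\]
This identity is quadratic in $v$. By (F3), each $v\in V$ lies in a plane containing three pairwise independent idempotents. Hence the identity holds on all of $V$. It says that $t1+X\mapsto t+\sqrt6\rho(X)$ is a unital Jordan representation. By (F3), $d\le4$ and $M$ is a sum of copies of $\F_d^3$, with $\rho(X)=X/\sqrt6$.

Suppose that there are at least two copies. Take $c=\diag(2,-1,-1)/\sqrt6$. Let $m$ be the sum of the second basis vector of one copy and the third basis vector of another. Then $m\in M_-$, and $\ip{m^2}X=-X_{11}/\sqrt6$ for $X\in V$. So $m\cdot m=0$, contrary to \eqref{Ey}. Therefore $M=\F_d^3$ and
\[
u=\tfrac{\sqrt6}2\bigl(2\tr X^3+\xi^*X\xi\bigr).
\]

Conversely, consider this cubic. It is harmonic, and it is irreducible because its restriction to $\xi=0$ is. Identity \eqref{deg2} reduces to the Cayley--Hamilton relation $X^3=\frac12|X|^2X+\frac13\tr X^3$ for trace-free matrices. For $m=\xi$ we have $m^2=(\xi\xi^*)_0/\sqrt6$. Hence $\rho(m^2)m=\frac19|m|^2m$ and $m^2m^2=\frac13|m|^2m^2$, which gives \eqref{deg4}. So \eqref{H} holds with $Q=|X|^2+\frac7{27}|\xi|^2$. \qed

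\section{Quasicomposition algebras}\label{sec:quasi}

Let $(\mathbb B,\diamond)$ be a Euclidean space with a nonzero bilinear product. Suppose that it has an isometric involution $\sigma$ with $(x\diamond y)^\sigma=y^\sigma\diamond x^\sigma$ and $\ip{x\diamond y}{z}=\ip{x}{z\diamond y^\sigma}$. It is a \emph{quasicomposition algebra} if
\[
x\diamond(x^\sigma\diamond(x\diamond y))=|x|^2\,x\diamond y .
\]
We use the following results of \cite[Theorems 5.3, 6.3, 7.1]{FT}. The dimension $\delta$ of the kernel of $y\mapsto x\diamond y$ is the same for all $x\neq0$, and is called the \emph{defect}. If $\delta=0$, then $|x\diamond y|=|x||y|$. The cubic $\ip{x_1\diamond x_2}{x_3^\sigma}$ on $\mathbb B^3$ is a radial eigencubic, and it is exceptional when $\delta>0$. Its algebra is the \emph{triple} of $\mathbb B$.

Two algebras are \emph{orthogonally isotopic} if there are linear isometries $f_1,f_2,f_3$ with $f_3(x\diamond y)=f_1(x)\diamond' f_2(y)$. The algebras in the next theorem are shown to be quasicomposition in \cite[\S5]{FT}.

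\begin{theorem}\label{thm:quasi}
A Euclidean quasicomposition algebra is orthogonally isotopic to exactly one of the following:
\begin{enumerate}
\item[(i)] $\R$, $\C$, $\mathbb H$ or $\mathbb O$, with $\delta=0$;
\item[(ii)] $\R^3$ or $\R^7$ with the cross product, with $\delta=1$;
\item[(iii)] the vector color algebra $\C^3$, where $x\diamond y=\overline{x\times y}$, with $\delta=2$.
\end{enumerate}
In particular its dimension is $1,2,3,4,6,7$ or $8$. The exceptional Hsiang algebras that are triples are exactly those of dimensions $9$, $18$ and $21$.
\end{theorem}

\begin{proof}
For $\delta=0$ this is Hurwitz's theorem. Let $\delta>0$ and $k=\dim\mathbb B$. The triple is an orthogonal sum $\mathbb T_1\oplus\mathbb T_2\oplus\mathbb T_3$ of $k$-dimensional linear spaces of critical points of $u$. By Theorem~\ref{thm:radial}, $k\in\{3,4,5,6,7,9,10,18\}$, and $k$ determines $u$.

\emph{The cases $k=3,6,7$.} By uniqueness, $u$ is congruent to the cubic of the corresponding triple in (ii) or (iii). That is, $u$ is $\det$ on $\R^3\otimes\R^3$, or $\re\det$ on $\C^3\otimes_\C\C^3$, or $\ip{x_1\times x_2}{x_3}$ on $\R^7\otimes\R^3$. In each case the critical points are the tensors of rank at most one. In the complex case the complex span of $\mathbb T_i$ still consists of such tensors.

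A linear space of tensors of rank at most one has a common left factor or a common right factor. Two maximal spaces of opposite kinds intersect. So, after a transposition if $k\ne7$, each $\mathbb T_i$ is the space of all $x\otimes v_i$, where $v_1,v_2,v_3$ is an orthonormal or unitary basis. Hence the trilinear form of $\mathbb B$ is, up to three isometries, a multiple of that of the model algebra. The quasicomposition identity fixes the absolute value of the multiple, and its sign can be absorbed in one of the isometries.

\emph{The cases $k=4,10,18$.} Here $u$ has type III with $d=1,4,8$, and $k=2d+2$. The complex span of $\mathbb T_i$ consists of elements with $Z^\#=0$ and has complex dimension at least $d+1$. The largest complex linear spaces of such elements have dimensions $1$, $5$, $6$ for $d=1,4,8$; they correspond to linear spaces on the Severi varieties \cite{LM}. This excludes $d=1$ and $d=8$. For $d=4$ the space is $\Lambda^2\C^6$, the elements with $Z^\#=0$ are the decomposable bivectors, and $\mathbb T_i=v_i\wedge\C^6$. Any two such spaces intersect, a contradiction.

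\emph{The cases $k=5,9$.} Here $u=\tr X^3$ on $H_4^0(\C)$ or $H_4^0(\mathbb H)$. The critical points are the matrices with scalar square. So $\mathbb T_1$ has a basis of anticommuting Hermitian involutions $\gamma_1,\dots,\gamma_k$. Nine anticommuting symmetric involutions of $\R^{16}$ generate the full real matrix algebra, so they cannot all be $\mathbb H$-linear. This excludes $k=9$.

For $k=5$ the matrices $i\gamma_j\gamma_l$ with $j<l$ form a basis of $\mathbb T_1^\perp$ and identify it with $\Lambda^2\R^5$. An element of $\mathbb T_1^\perp$ has scalar square exactly when the corresponding bivector is decomposable. A linear space of decomposable bivectors in $\R^5$ has dimension at most $4$, whereas $\dim\mathbb T_2=5$.

The seven algebras have distinct dimensions, so no two are isotopic.
\end{proof}

\section{Concluding remarks}

One case of the classification of all cubic minimal cones is not settled here. We have neither constructed nor excluded an irreducible cubic with minimal zero set that is \emph{not harmonic}. By (F1) such a cubic would be nonradial. The extra term $|x^2|^2\tr L(x)$ in its equation destroys the fusion rule of Lemma~\ref{lem:expand}(ii), and the altered equation has many reducible solutions, such as a linear form times a minimal quadric. If no such irreducible cubic exists, then Theorem~\ref{thm:harmonic} lists all irreducible cubic minimal cones.

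Theorem~\ref{thm:radial} turns statements about all known Hsiang algebras into statements about all of them. For example, Tkachev \cite[Theorem~D]{TkCh} proves that every known Hsiang cubic is stationary for the ratio of the uniform and $L^2$ norms on harmonic cubics, and leaves open only the hypothetical exceptional ones. There are none.

Theorem~\ref{thm:quasi} classifies up to isotopy, and we have not enumerated the isomorphism classes within each isotopy class. Positivity of the metric was used throughout, notably in Proposition~\ref{prop:dbig} and Lemma~\ref{lem:spectrum}. Other signatures and other ground fields would need new arguments.

\end{document}
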